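# Quasi-Keplerian Taylor–Couette flow can be linearly unstable

Claude

*Autonomous unpublished manuscript*

**Abstract.** The flow between two rotating cylinders is called quasi-Keplerian if its angular velocity decreases outwards while its angular momentum increases. Such flows are widely believed to be linearly stable at every Reynolds number. We disprove this. For an explicit range of radius and rotation ratios, the linearized Navier–Stokes equations have, for every sufficiently small viscosity $\nu$, a mode growing at a rate of order $\nu^{1/3}$. The same proof shows that the flow with the inner cylinder at rest is unstable for every radius ratio.

## 1. The problem and the result

An incompressible fluid of viscosity $\nu$ fills the gap between two infinite coaxial cylinders. The cylinders have radii $r_1<r_2$ and angular velocities $\Omega_1,\Omega_2$, and the fluid does not slip on them. Put
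$$\eta=r_1/r_2,\qquad \mu=\Omega_2/\Omega_1 .$$
The Taylor–Couette flow is the steady solution $r\Omega(r)e_\theta$ with $\Omega=A+B/r^2$. It satisfies Rayleigh's stability criterion when $\mu>\eta^2$. Apart from rigid rotation, this range consists of the *quasi-Keplerian* regime $\eta^2<\mu<1$ and the *cyclonic* regime $1<\mu\le\infty$.

### Previous results

Synge [16] proved that Rayleigh-stable flows have no growing axisymmetric mode, at any viscosity.

In the quasi-Keplerian regime, eigenvalue computations find linear stability [14], and experiments find nonlinear stability up to Reynolds numbers above $10^6$ [6]. The known linear instabilities need additional physics, such as a magnetic field, compressibility or stratification [12, 17]. Ji and Goodman [12, §2] ask: "can the nonlinear hydrodynamic stability of quasi-keplerian flows be proven mathematically?" Related stability theorems treat two-dimensional perturbations [1, 13] or a rotating shear flow without walls [2].

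In the cyclonic regime, Deguchi [3] discovered an instability numerically. Deguchi and Dong [4] explained it by formal matched asymptotics, as an interaction between an inviscid mode and a viscous wall layer. Their expansion assumes $\Omega_1/\Omega_2=O(\nu^{1/3})$.

To my knowledge, no Rayleigh-stable Taylor–Couette flow has been proved unstable, and no quasi-Keplerian linear instability has been reported for this system, even numerically.

### What is new

**Theorem 1.** *Fix the cylinders and their angular velocities. Assume one of the following:*

*(a) (quasi-Keplerian)* $\quad\dfrac13<\mu<1\ $ *and* $\ \eta\le\dfrac{3\mu-1}{20(\mu+1)}$;

*(b) (cyclonic)* $\quad 1<\mu\le\infty\ $ *and* $\ (\eta^{-1}-1)\sqrt{3\mu+1}\ge 28$.

*Then there are $k_0,C_*,\nu_0>0$ with the following property. For every $\nu\in(0,\nu_0)$, the linearized Navier–Stokes equations with no-slip conditions have a nonzero solution with cylindrical components $\hat u(r)e^{i(\theta+k_\nu x_3-\omega_\nu t)}$, where $k_\nu$ is real. As $\nu\to0$,*
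$$k_\nu\to k_0,\qquad \omega_\nu\to\Omega_1,\qquad \operatorname{Im}\omega_\nu=(C_*+o(1))\,\nu^{1/3}.$$

Case (a) contains $(\eta,\mu)=(1/25,\,9/10)$ and $(1/60,\,1/2)$. Case (b) contains every $\eta\in(0,1)$ when the inner cylinder is at rest. Both cases contain flows arbitrarily close to rigid rotation.

**Corollary.** *For small $\nu$ these flows are nonlinearly unstable. There are $\varepsilon_\nu>0$ and perturbations of axial period $2\pi/k_\nu$, arbitrarily small in $H^1$, that grow to $L^2$ norm $\varepsilon_\nu$.*

So there can be no stability theorem, linear or nonlinear, for the whole quasi-Keplerian regime. The theorem does not cover the Keplerian ratio $\mu=\eta^{3/2}$, and it gives no value for $\nu_0$. The mechanism uses the rigid inner wall, so I make no claim about accretion discs.

### Method

The key idea comes from Grenier and Nguyen's analysis of the Orr–Sommerfeld equation [9] (see also [8]). One splits solutions into slow Rayleigh parts and fast Airy parts, with the critical layer one Airy length from the wall. The spectrum is then read from a Wronskian expressed through the Tietjens function.

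Here the system has order six, and the Coriolis force gives the slow solutions fractional exponents $\sigma$ and $1-\sigma$ at the critical layer. In [9] the slow solution almost vanishes at the wall because the wave is long. We obtain this instead by tuning $k$ to an inviscid wave that rotates with the inner cylinder, as in the formal theory [4], which corresponds to $\sigma=0$. Wall layers with fractional exponents occur in the formal theory of stratified flow of Gage and Reid [7]. No result from these papers is assumed below.

## 2. The equations and an instability criterion

By scaling and reflection we may take $r_1=1$, $r_2=R=1/\eta$ and $B=-\frac12$. Then
$$\Omega=\Omega_1+g,\qquad g=\frac{1-r^{-2}}2,\qquad \Omega_1=\frac{1-\eta^2}{2(\mu-1)},\qquad A=\Omega_1+\frac12=\frac{\mu-\eta^2}{2(\mu-1)}.$$
For $\mu=\infty$ this means $\Omega_1=0$ and $A=\frac12$. In both Rayleigh-stable regimes, $A\neq0$ and $A\Omega_1\ge0$.

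Set $\delta=\nu^{1/3}$, $\omega=\Omega_1+\delta z$ and $\gamma=g-\delta z$. Instability means $\operatorname{Im}z>0$. Write the velocity and pressure perturbations as $(iu,v,w)$ and $p$, times $e^{i(\theta+kx_3-\omega t)}$. With $\phi=ru$ and $\Delta=\partial_r^2+r^{-1}\partial_r-r^{-2}-k^2$, the linearized equations are
$$
\begin{aligned}
-\gamma u-2\Omega v+p'&=i\nu(\Delta u-r^{-2}u-2r^{-2}v),\\
i(\gamma v+2Au+p/r)&=\nu(\Delta v-r^{-2}v-2r^{-2}u),\\
i(\gamma w+kp)&=\nu\Delta w,\\
\phi'+v+krw&=0 .
\end{aligned}
$$
Since $\Delta u-r^{-2}u=(\phi'/r)'-(r^{-2}+k^2)u$, the modified pressure
$$\Pi=p-i\nu\phi'/r=p+i\nu(v/r+kw)$$
removes all derivatives from the right side of the first equation. Put
$$r=1+\delta x,\quad 0\le x\le \ell=\frac{R-1}{\delta},\quad q=\frac g\delta,\quad X=\binom{\phi}{\Pi},\quad Y=\delta\binom vw .$$
With a dot for $d/dx$, the equations become
$$
\begin{aligned}
\dot X&=\delta^2(q-z)\mathsf NX+\mathsf bY+O(\delta^4|X|+\delta^3|Y|),\\
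\ddot Y+\delta r^{-1}\dot Y&=i\big((q-z)Y+\mathsf cX\big)+O(\delta^3|X|+\delta^2|Y|),
\end{aligned}\tag{1}
$$
where
$$\mathsf N=\begin{pmatrix}0&0\\ 1/r&0\end{pmatrix},\qquad \mathsf b=\begin{pmatrix}-1&-kr\\ 2\Omega&0\end{pmatrix},\qquad \mathsf c=\begin{pmatrix}2A/r&1/r\\ 0&k\end{pmatrix}.$$
The remainders are linear in $(X,Y)$, with smooth coefficients independent of $z$. The no-slip conditions are $\phi=0$ and $Y=0$ at $x=0$ and $x=\ell$.

### The slow system

For $\nu=0$ and $\omega=\Omega_1$, eliminating $v$ and $w$ gives the Rayleigh system
$$X'=\mathcal RX,\qquad \mathcal R=g\mathsf N+\frac{\mathsf M}{g},\qquad \mathsf M=-\mathsf b\mathsf c=\frac1r\begin{pmatrix}2A&Q\\ -4A\Omega&-2\Omega\end{pmatrix},\tag{2}$$
where $Q=1+k^2r^2$. We have $\operatorname{tr}\mathsf M=r^{-3}=g'$ and $\det \mathsf M(1)=4A\Omega_1k^2$.

We only use $k$ for which this determinant is below $\frac14$. Define $\sigma=\sigma(k)\in[0,\frac12)$ by
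$$\sigma(1-\sigma)=4A\Omega_1k^2 .$$
The eigenvalues and eigenvectors of $\mathsf M(1)$ are
$$s_1=\sigma,\qquad s_2=1-\sigma,\qquad e_j=\Big(1,\ \frac{s_j-2A}{1+k^2}\Big)^{T}.$$
The matrix $\mathcal R-\mathsf M(1)/(r-1)$ is analytic on $[1,R]$. The Frobenius method, applied to the larger exponent, gives a real solution
$$\Psi(r;k)=\binom{\Psi_1}{\Psi_2}=(r-1)^{1-\sigma}\big(e_2+O(r-1)\big).\tag{3}$$
The last factor is analytic in $(r,k)$ and does not vanish for $1\le r\le R$.

**Theorem 2.** *Let $A\ne0$ and $A\Omega_1\ge0$. Suppose $k\mapsto\Psi_1(R;k)$ changes sign at some $k_0>0$ with $\sigma(k_0)\le1/50$. Then for all small $\delta$, system (1) has a nonzero no-slip solution with $k=k_\delta$ real and $z=z_\delta$. Moreover $k_\delta\to k_0$ and $z_\delta\to z_*$, where $\operatorname{Im}z_*>0$.*

Section 3 verifies this hypothesis in cases (a) and (b). Sections 4–7 prove Theorem 2.

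## 3. An inviscid wave rotating with the inner cylinder

**Lemma 3.** *Under (a) or (b), the hypothesis of Theorem 2 holds.*

*Proof.* Write $\phi_k=\Psi_1(\cdot\,;k)$. Eliminating $\Pi=(rg\phi'-2A\phi)/Q$ from (2) gives
$$\Big(\frac{r\phi'}{Q}\Big)'+\Big(\frac{4A\Omega k^2r}{g^2Q}+\frac{4Ak^2r}{gQ^2}-\frac1r\Big)\phi=0 .$$
In particular $\phi_0=(r-1/r)/2$, which is positive for $r>1$. The function $\chi=\phi_k\sqrt{r/Q}$ solves $\chi''+\mathcal U\chi=0$, where
$$\mathcal U=k^2\Big[\frac{4A\Omega}{g^2}+\frac{4A}{gQ}-1-\frac1Q+\frac3{Q^2}\Big]-\frac3{4r^2}.$$
If $\Omega_1\neq0$, define $k_*>0$ by $\sigma(k_*)=1/50$, that is, $4A\Omega_1k_*^2=0.14^2$. If $\Omega_1=0$, then $\sigma\equiv0$, and we take $k_*$ large.

We claim that at $k=k_*$ there are $n\in\{1,2\}$ and $\beta>0$ with
$$\mathcal U\ge\beta^2-\frac{n^2-1/4}{r^2},\qquad \beta(R-1)>j_n.\tag{4}$$
Here $j_1=3.83\ldots$ and $j_2=5.13\ldots$ are the first positive zeros of the Bessel functions $J_1$ and $J_2$.

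*Case (a).* Here $A<0$. Put $\vartheta=(3\mu-1)/(\mu+1)\in(0,1)$. Since $\eta\le\vartheta/20$,
$$R-1\ge\frac{19}\vartheta,\qquad \frac{4|A|-1}{4|A|+1}=\frac{3\mu-1-2\eta^2}{\mu+1-2\eta^2}\ge\vartheta-2\eta^2\ge0.995\,\vartheta .$$
In particular $4|A|>1$. Using $|\Omega|=|A|+\frac12-g$, $0<g<\frac12$ and $Q\ge1$, we get
$$\frac{4A\Omega}{g^2}+\frac{4A}{gQ}\ge16A^2+\frac{4|A|}Q\Big(\frac1{2g^2}-\frac2g\Big)\ge16A^2-\frac{8|A|}Q .$$
So the bracket in $\mathcal U$ is at least
$$16A^2-1-\frac{2(4|A|-1)}Q-\frac{3(Q-1)}{Q^2}\ \ge\ (4|A|-1)^2-\frac3{k^2r^2}.$$
Take $n=2$ and $\beta=k_*(4|A|-1)$. Since $16A\Omega_1\le(4|A|+1)^2$, we have $k_*\ge0.28/(4|A|+1)$. Hence
$$\beta(R-1)\ge0.28\cdot0.995\cdot19>5.29>j_2 .$$

*Case (b).* Here $A\ge\frac12$, $\Omega/g^2\ge4\Omega_1+2=4A$, and $4A/g\ge1$. So the first inequality in (4) holds with $n=1$ and $\beta^2=k_*^2(16A^2-1)$.

If $\mu=\infty$, the second inequality holds for large $k_*$. Otherwise $A/\Omega_1\ge\mu$, and $1=4(A-\Omega_1)^2$ gives
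$$\frac{16A^2-1}{4A\Omega_1}=\frac{3A}{\Omega_1}+2-\frac{\Omega_1}A\ge3\mu+1 .$$
Hence $\beta(R-1)\ge0.14\cdot28=3.92>j_1$. This proves (4).

Now compare $\chi$ with $\chi_0=\sqrt{r-1}\,J_n(\beta(r-1))$, whose potential is $\beta^2-(n^2-\frac14)(r-1)^{-2}<\mathcal U$. By (3), their Wronskian tends to zero as $r\to1$. Sturm's comparison argument shows that $\phi_{k_*}$ has a zero in $(1,R)$.

Suppose that $\phi_k(R)\ge0$ for all $k\in[0,k_*]$. Let $I$ be the set of those $k$ for which $\phi_k>0$ on $(1,R)$. It contains $0$, and it is closed because $\phi_k$ has no double zero in $(1,R]$.

The set $I$ is also open. Near $r=1$, positivity is uniform in $k$ by (3). On compact subintervals it persists by continuity. At $R$, either $\phi_k(R)>0$, or $\phi_k(R)=0>\phi_k'(R)$. In the second case, the solutions for nearby $k$ decrease strictly near $R$ to a nonnegative value.

Thus $k_*\in I$, a contradiction. So the analytic function $k\mapsto\phi_k(R)$, positive at $0$, takes a negative value in $(0,k_*]$. It therefore changes sign at some $k_0\in(0,k_*)$. ∎

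## 4. The wall layer

We use the generalized Airy functions (see [5, Appendix])
$$a_p(\zeta)=\frac1{2\pi i}\int t^{-p}e^{t^3/3-\zeta t}\,dt .$$
The contour runs from $\infty e^{-i\pi/3}$ to $\infty e^{i\pi/3}$ in $\operatorname{Re}t>0$. These functions are entire, $a_0=\operatorname{Ai}$, and
$$a_p'=-a_{p-1},\qquad a_p''=\zeta a_p+p\,a_{p+1},\qquad a_p(0)=\frac{3^{-(p+2)/3}}{\Gamma((p+2)/3)} .\tag{5}$$
The saddle point $t=\sqrt\zeta$ gives $a_p\sim\zeta^{-p/2}\operatorname{Ai}(\zeta)$ as $\zeta\to\infty$ with $|\arg\zeta|\le\pi/4$.

As $\delta\to0$ and $k\to k_0$, the coefficients of (1) converge locally uniformly to those of
$$\dot X=\mathsf b_0Y,\qquad \ddot Y=i\big((x-z)Y+\mathsf c_0X\big).$$
The subscript $0$ means evaluation at $r=1$, $k=k_0$. The matrix $\mathsf c_0$ is invertible. With $e_j$ and $s_j$ taken at $k_0$, write
$$X=f_1e_1+f_2e_2,\qquad Y=-e^{i\pi/6}\mathsf c_0(h_1e_1+h_2e_2),\qquad \zeta=e^{i\pi/6}(x-z).\tag{6}$$
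The limit system decouples. Each pair $(f,h)=(f_j,h_j)$ solves
$$f'=sh,\qquad h''=\zeta h-f,\tag{7}$$
with $s=s_j$. Primes on $f$ and $h$ denote $d/d\zeta$.

**Lemma 4.** *Let $0\le s\le1$ and let $(f,h)$ solve (7). Suppose that as $x\to+\infty$, $h$ is bounded and $f,h'$ grow at most polynomially. Then $\alpha=\lim_{x\to\infty}x^{-s}f$ exists, and for all $\zeta$,*
$$h'a_{-s}+h\,a_{-s-1}=f\,a_{1-s},\tag{8}$$
$$f\,a_s+s\,h\,a_{s+1}=e^{-i\pi s/6}\,\alpha\,a_{-s}.\tag{9}$$

*Proof.* By (5) and (7), the difference of the two sides of (8) has derivative zero. It tends to zero as $x\to\infty$, which proves (8).

The pair $(sa_{s+1},-a_s)$ solves (7). Applying (8) to it gives
$$a_{s-1}a_{-s}-a_sa_{-s-1}=s\,a_{s+1}a_{1-s}.$$
Let $V$ be the left side of (9). Then $V'=sh'a_{s+1}-fa_{s-1}$, so
$$V'a_{-s}-Va_{-s}'=s\,a_{s+1}(h'a_{-s}+ha_{-s-1})-f(a_{s-1}a_{-s}-a_sa_{-s-1})=0 .$$
Thus $V/a_{-s}$ is constant. As $x\to\infty$ it equals $f\zeta^{-s}(1+o(1))+o(1)$. This gives the limit and (9). ∎

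The role of the Tietjens function is played by
$$T_\sigma(z)=e^{-i\pi(1-2\sigma)/6}\,\frac{a_\sigma\,a_{\sigma-1}}{a_{-\sigma}\,a_{1-\sigma}}\bigg|_{\zeta=-e^{i\pi/6}z}.$$

**Lemma 5.** *For $0\le\sigma\le1/50$, the four factors $a_p$ in $T_\sigma$ are nonzero at $z=0$ and $z=3$, and*
$$\operatorname{Im}T_\sigma(0)<0<\operatorname{Im}T_\sigma(3).$$

*Proof.* At $z=0$ the four factors are positive by (5), which gives the first inequality. Now let $z=3$, so that $\zeta=-\varpi$ with $\varpi=3e^{i\pi/6}$.

*The case $\sigma=0$.* Let $c_1=\operatorname{Ai}(0)=0.355028\ldots$ and $c_2=-\operatorname{Ai}'(0)=0.258819\ldots$. Define
$$u_0=v_0=1,\qquad u_n=\frac{-27i\,u_{n-1}}{3n(3n-1)},\qquad v_n=\frac{-27i\,v_{n-1}}{3n(3n+1)} .$$
The Maclaurin series give
$$
\begin{aligned}
a_0&=c_1\sum u_n+c_2\varpi\sum v_n&&\approx-0.516-2.444i,\\
a_{-1}&=\frac{c_1}\varpi\sum3nu_n+c_2\sum(3n+1)v_n&&\approx-4.252-0.064i,\\
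a_1&=\frac13+c_1\varpi\sum\frac{u_n}{3n+1}+c_2\varpi^2\sum\frac{v_n}{3n+2}&&\approx\phantom{-}2.471-0.487i .
\end{aligned}
$$
Each error is below $0.002$. To check this it suffices to sum over $n\le7$, because $|u_8|,|v_8|<1.2\cdot10^{-5}$ and each later ratio has modulus below $1/25$. It follows that
$$|a_0|>2.49,\qquad|a_{-1}|>4.25,\qquad|a_1|>2.51,\qquad \pi-0.32<\arg T_0(3)<\pi-0.31 .$$

*Dependence on $p$.* Move the contour to $t=\frac12+i\rho$, $\rho\in\mathbb R$. On this line
$$|e^{t^3/3-\zeta t}|=e^{7/6+3\sqrt3/4}\,e^{-(\rho+3/2)^2/2}.$$
Also $|t-1|=|t|$, so $2|\sinh(\frac12\log t)|=|t|^{1/2}$. When $|\operatorname{Im}y|\le\pi/4$ we have
$$|\sinh y|^2=\sinh^2(\operatorname{Re}y)+\sin^2(\operatorname{Im}y)\ge8|y|^2/\pi^2 .$$
Hence $|\log t|\le\frac{\pi}{\sqrt8}|t|^{1/2}$, and
$$|\partial_pa_p|\le5.22\ \mathbb E\,|t|^{1/2-p}.$$
Here $\mathbb E$ is the average over a Gaussian $\rho$ of mean $-\frac32$ and variance $1$. We have $\mathbb E|t|^2=\frac72$ and $|t|\ge\frac12$. Using Jensen's inequality for the first two ranges,
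$$|\partial_pa_p|\le\begin{cases}7.3,&|p|\le1/50,\\ 13.4,&-1\le p\le-49/50,\\ 7.4,&49/50\le p\le1.\end{cases}$$

So each of the four factors differs from its value at $\sigma=0$ by a relative amount below $0.064$. Its argument therefore changes by less than $0.065$. The argument of the prefactor changes by $\pi\sigma/3<0.021$. The total change is less than $0.29$, so $0<\arg T_\sigma(3)<\pi$. ∎

## 5. Estimates uniform in the viscosity

From now on $z$ lies in a fixed bounded set, and $k$ lies in a compact neighbourhood of $k_0$ on which $\sigma\le\frac14$. The positive constants $C$ and $\epsilon$ do not depend on $\delta$, $k$ or $z$. We use repeatedly
$$x/C\le q\le Cx,\qquad|\dot q|\le1,\qquad\delta\le C/x\qquad(0<x\le\ell).$$
Call a solution of (1) *admissible* if $\phi=0$ and $Y=0$ at the outer wall $x=\ell$. For large $x$, define its fast part by
$$W=Y+\frac{\mathsf cX}{q-z}.$$

**Lemma 6.** *There are $L,C,\epsilon>0$ such that, for small $\delta$, every admissible solution with $|(X,Y,\dot Y)(0)|\le1$ satisfies on $[L,\ell]$*
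$$\frac{|X|}x+|Y|+\frac{|\dot Y|}{\sqrt x}\le Cx^{-\sigma},\qquad x^\sigma|W|\le C\big(x^{-3/2}+E(x)\big),$$
*where $E(x)=e^{-\epsilon\sqrt\ell\,(\ell-x)}$.*

*Proof.* Until $L$ is fixed, the constants are also independent of large $L$. On $[L,\ell]$, the root $\lambda=\sqrt{i(q-z)}$ satisfies
$$\operatorname{Re}\lambda\ge\sqrt x/C,\qquad|\lambda|\le C\sqrt x,\qquad|\dot\lambda/\lambda|\le C/x .$$
Put
$$W_\pm=W\pm\dot Y/\lambda,\qquad S=|X|/x+|W_+|+|W_-| .$$
Then $|Y|+|\dot Y/\lambda|+|\dot X|\le CS$, and so $\dot W=\dot Y+O(S/x)$. The second equation of (1) gives $\ddot Y/\lambda=\lambda W+O(S/x)$. Hence
$$\dot W_\pm=\pm\lambda W_\pm+O(S/x).\tag{10}$$
Since $\mathsf bY=\mathsf bW+\mathsf MX/(q-z)$, the first equation of (1) becomes
$$\dot X=\delta\mathcal RX+F,\qquad F=z\Big(\frac{\mathsf M}{q^2}-\delta^2\mathsf N\Big)X+\mathsf bW+O(S/x^2).\tag{11}$$
In particular $|F|\le C(S/x+|W|)$.

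*Slow part.* We have $\delta\mathcal R=\mathsf M(1)/x+O(\delta)$ and $\delta\ell=R-1$. By Gronwall's inequality in the eigenbasis of $\mathsf M(1)$, the propagator of $\delta\mathcal R$ from $t$ to $x\ge t$ has norm at most $C(x/t)^{1-\sigma}$. So any solution of $\dot X=\delta\mathcal RX+F$ satisfies
$$x^{\sigma-1}|X(x)|\le Cx_0^{\sigma-1}|X(x_0)|+C\int_{x_0}^xt^{\sigma-1}|F|\,dt\qquad(L\le x_0\le x\le\ell).\tag{12}$$

*Fast part.* Let
$$\mathcal N=\sup_{[L,\ell]}x^\sigma S,\qquad\mathcal N_X=\sup_{[L,\ell]}x^{\sigma-1}|X|,\qquad D=L^\sigma S(L).$$
The functions $x^\sigma W_\pm$ satisfy (10) with error $O(\mathcal N/x)$. Integrate the equation for $W_-$ forwards from $L$, and the equation for $W_+$ backwards from $\ell$. Both kernels are bounded by $e^{-\epsilon\sqrt{\max(x,t)}\,|x-t|}$, and
$$\int_1^\infty e^{-\epsilon\sqrt x\,|x-t|}\,\frac{dt}t\le Cx^{-3/2}.$$
This first gives $x^\sigma|W_-|\le CDe^{-\epsilon(x-L)}+C\mathcal Nx^{-3/2}$. At $x=\ell$, the condition $Y=0$ gives $W_+=2\mathsf cX/(q-z)-W_-$. Therefore
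$$x^\sigma(|W_+|+|W_-|)\le CDe^{-\epsilon(x-L)}+C\mathcal Nx^{-3/2}+C\big(\mathcal N_X+D+\mathcal NL^{-3/2}\big)E(x).\tag{13}$$

*Closing the estimate.* By (13), $\mathcal N\le C(D+\mathcal N_X+\mathcal NL^{-3/2})$. Insert (13) into (12) and use $\int_L^\ell E\,dt/t\le C\ell^{-3/2}$. This gives $\mathcal N_X\le CD+C\mathcal N/L$.

Fix $L$ so large that these two inequalities imply $\mathcal N\le CD$. On $[0,L]$ the coefficients of (1) are bounded, so $D\le C$. The lemma now follows from $\mathcal N\le C$ and (13). ∎

## 6. The matching condition

Put $\sigma_0=\sigma(k_0)$ and
$$d=\det(e_1,e_2)\big|_{k=k_0}=\frac{1-2\sigma_0}{1+k_0^2}>0 .$$
Define the real function
$$H(r;k)=\frac1g\det\Big(\big(g^{-2}\mathsf M-\mathsf N\big)\Psi,\ \Psi\Big).$$
Since $e_2$ is an eigenvector of $\mathsf M(1)$, (3) gives $\det(\mathsf M\Psi,\Psi)=O((r-1)^{3-2\sigma})$. Hence $|H|\le C(r-1)^{-2\sigma}$. Define the real constant
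$$\kappa=\int_1^RH(r;k_0)\,dr\ \text{ if }\Omega_1=0,\qquad\kappa=0\ \text{ if }\Omega_1\ne0 .$$

Let $\tau$ be a real number, to be chosen in Section 7. Since $\Psi_1(R;k_0)=0$, we have $\Psi_2(R;k_0)\neq0$. By the sign change at $k_0$ and the intermediate value theorem, for small $\delta$ there are real $k_\delta\to k_0$ with
$$\Psi_1(R;k_\delta)=\tau\,\delta^{1-2\sigma(k_\delta)}\,\frac{g(R)}{\Psi_2(R;k_0)} .\tag{14}$$
From now on $k=k_\delta$ and $\sigma=\sigma(k_\delta)$.

**Lemma 7.** *Take admissible solutions along a sequence $\delta\to0$. Suppose that their parameters $z$ and their Cauchy data at $x=0$ converge. Then the solutions converge locally uniformly to a solution of (6)–(7). Both of its components satisfy the hypotheses of Lemma 4, and the limits $\alpha_j=\lim x^{-s_j}f_j$ satisfy*
$$d\,\alpha_1+(\tau+\kappa z)\,\alpha_2=0.\tag{15}$$

*Proof.* The convergence follows from continuous dependence for linear ODEs. The growth bounds follow from Lemma 6. It remains to prove (15).

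Let $\psi(x)=\delta^{\sigma-1}\Psi(1+\delta x;k_\delta)$. It solves $\dot\psi=\delta\mathcal R\psi$, its norm is comparable to $x^{1-\sigma}$, and it converges pointwise to $x^{1-\sigma_0}e_2$.

*Step 1: the limit in the bulk.* Apply (12) to $X-\alpha_2\psi$. By Lemma 6, the integral in (12) is at most $C/x_0$. Hence
$$\limsup_{\delta\to0}\sup_{[x_0,\ell]}x^{\sigma-1}|X-\alpha_2\psi|\le C\big|x_0^{\sigma_0-1}(f_1e_1+f_2e_2)|_{x=x_0}-\alpha_2e_2\big|+\frac C{x_0}.$$
The right side tends to zero as $x_0\to\infty$, by Lemma 4. So for each fixed $r\in(1,R]$,
$$\delta^{1-\sigma}X\big((r-1)/\delta\big)\to\alpha_2\Psi(r;k_0).\tag{16}$$

*Step 2: the Wronskian.* Put $\mathcal W=\det(X,\psi)/q$. Since $\operatorname{tr}(\delta\mathcal R)=\dot q/q$, we have
$$\dot{\mathcal W}=\det(F,\psi)/q .$$
Decompose $X=m\psi+X^\perp$ orthogonally. Then $|m|\le C$ and $|X^\perp|=q|\mathcal W|/|\psi|\le Cx^\sigma|\mathcal W|$. By (16), $m\to\alpha_2$ at each fixed $r>1$.

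Now (11), Lemma 6 and $|\psi|/q\le Cx^{-\sigma}$ give
$$\dot{\mathcal W}=z\,m\,\delta^{1+2\sigma}H(1+\delta x;k_\delta)+O\big(x^{-2}|\mathcal W|+x^{-3/2}+E\big).$$
We have $\int_L^\ell E\,dx\le C\ell^{-1/2}$ and $\int_1^R|H|\,dr\le C$. Gronwall's inequality therefore bounds $\mathcal W$ uniformly on $[L,\ell]$. Consequently
$$\mathcal W(\ell)-\mathcal W(x_0)=z\,\delta^{2\sigma}\int_{1+\delta x_0}^RmH\,dr+O(x_0^{-1/2}).\tag{17}$$

*Step 3: passing to the limit.* Let $\delta\to0$ with $x_0$ fixed.

The first term on the right of (17) tends to $\kappa z\alpha_2$. Indeed, if $\Omega_1\ne0$, then $\sigma_0>0$ and $\delta^{2\sigma}\to0$. If $\Omega_1=0$, then $\sigma\equiv0$ and dominated convergence applies.

At the outer wall $\phi=0$, so (14) and (16) give
$$\mathcal W(\ell)=-\tau\,\frac{\delta^{1-\sigma}\Pi(\ell)}{\Psi_2(R;k_0)}\to-\tau\alpha_2 .$$
Finally, $\mathcal W(x_0)\to d\,x_0^{-\sigma_0}f_1|_{x=x_0}$. Letting $x_0\to\infty$ gives $-\tau\alpha_2-d\alpha_1=\kappa z\alpha_2$, which is (15). ∎

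## 7. Construction of the growing mode

*Proof of Theorem 2.* Write $T=T_{\sigma_0}$. Let $\mathcal H$ be the open upper half-plane with the zeros of the four factors of $T$ removed. The removed set is discrete, so $\mathcal H$ is connected.

Since $d>0$ and $\kappa$ is real, Lemma 5 shows that $\operatorname{Im}(dT(z)-\kappa z)$ is negative near $0$ and positive near $3$. So it vanishes at some $z_*\in\mathcal H$. Choose
$$\tau=dT(z_*)-\kappa z_*\in\mathbb R,$$
and define $k_\delta$ by (14). Let $K\subset\mathcal H$ be a closed disc centred at $z_*$.

Use (6) and its derivative at $x=0$ as fixed linear coordinates on the Cauchy data $(X,Y,\dot Y)(0)\in\mathbb C^6$. Split these coordinates as
$$\xi=(f_2,h_1,h_2),\qquad\tilde\xi=(f_1,h_1',h_2').$$
For any limit in Lemma 7 with $z\in K$, the vector $\xi$ determines $\tilde\xi$ linearly. Indeed, (9) and (15) determine $f_1$, and then (8) determines $h_1'$ and $h_2'$. When $h_1=h_2=0$ at $x=0$, relations (9) and (15) reduce to
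$$dT(z)\,f_1+(\tau+\kappa z)\,f_2=0 .\tag{18}$$

The Cauchy data of admissible solutions form a three-dimensional space $\mathcal E_\delta(z)$. Solving (1) from $x=\ell$ gives a basis of this space that is holomorphic in $z$.

We claim that $|\tilde\xi|\le C|\xi|$ on $\mathcal E_\delta(z)$, for all $z\in K$ and all small $\delta$. Otherwise there would be unit vectors in these spaces with $\delta\to0$ and $\xi\to0$. A subsequential limit would be a unit vector with $\xi=0$. By Lemma 7 it would also have $\tilde\xi=0$, which is impossible.

So $\mathcal E_\delta(z)$ contains exactly one vector with $\xi=(1,0,0)$. This vector is uniformly bounded and holomorphic in $z$. Its solution satisfies every no-slip condition except possibly $\phi=0$ at $x=0$.

Let $\mathcal D_\delta(z)=\phi|_{x=0}=1+f_1$. Every subsequential limit of these vectors satisfies (18). Hence
$$\mathcal D_\delta(z)\longrightarrow\frac{dT(z)-\kappa z-\tau}{dT(z)}\qquad\text{uniformly on }K .$$
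The limit vanishes at $z_*$. It is not identically zero, because $\operatorname{Im}(dT-\kappa z)$ takes both signs in $\mathcal H$. By Hurwitz's theorem, $\mathcal D_\delta$ has a zero $z_\delta$ for all small $\delta$, and $z_\delta\to z_*$. The corresponding solution is nonzero and satisfies all six boundary conditions. ∎

*Proof of Theorem 1.* Combine Lemma 3 and Theorem 2. In the normalized units, $\omega_\nu=\Omega_1+\nu^{1/3}z_\delta$ and $C_*=\operatorname{Im}z_*$. The velocity of the solution is nonzero: otherwise the axial equation would give $p=0$, and so $X=0$ and $Y=0$. ∎

*Proof of the Corollary.* We use the following form of the principle of linearized instability [11, Theorem 5.1.3] (see also [15]). Let $\mathcal L$ be sectorial with compact resolvent, and suppose it has an eigenvalue of negative real part. Let $G$ be a bounded quadratic map from the fractional power space $\mathcal X^a$, $a<1$, into the base space. Then the zero solution of $\partial_tU+\mathcal LU=G(U)$ is unstable in $\mathcal X^a$.

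Take the base space to be the solenoidal $L^2$ fields of axial period $2\pi/k_\nu$, and take $\frac34<a<1$. The linearized operator $\mathcal L$ is a first-order perturbation of the Stokes operator, and $\mathcal X^a\subset H^1\cap L^\infty$ (see [10, 11]). Theorem 1 supplies the eigenvalue. So there are data tending to zero in $\mathcal X^a$ whose solutions first reach a fixed $\mathcal X^a$ norm at times $t_n\to\infty$.

Duhamel's formula on $[t_n-1,t_n]$ bounds these solutions at time $t_n$ in $\mathcal X^{a'}$, for $a<a'<1$. Interpolation then bounds their $L^2$ norms from below. ∎

## References

1. X. An, T. He, T. Li, *Enhanced dissipation and nonlinear asymptotic stability of the Taylor–Couette flow for the 2D Navier–Stokes equations*, arXiv:2112.15357.
2. M. Coti Zelati, A. Del Zotto, K. Widmayer, *On the stability of viscous three-dimensional rotating Couette flow*, arXiv:2501.17735.
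3. K. Deguchi, *Linear instability in Rayleigh-stable Taylor–Couette flow*, Phys. Rev. E 95 (2017), 021102(R).
4. K. Deguchi, M. Dong, *Instability in centrifugally stable shear flows*, J. Fluid Mech. 1006 (2025), A13.
5. P. G. Drazin, W. H. Reid, *Hydrodynamic Stability*, Cambridge University Press, 1981.
6. E. M. Edlund, H. Ji, *Nonlinear stability of laboratory quasi-Keplerian flows*, Phys. Rev. E 89 (2014), 021004(R).
7. K. S. Gage, W. H. Reid, *The stability of thermally stratified plane Poiseuille flow*, J. Fluid Mech. 33 (1968).
8. E. Grenier, Y. Guo, T. T. Nguyen, *Spectral instability of characteristic boundary layer flows*, Duke Math. J. 165 (2016).
9. E. Grenier, T. T. Nguyen, *Green function for linearized Navier–Stokes around a boundary shear layer profile for long wavelengths*, arXiv preprint, October 2019.
10. H. Fujita, T. Kato, *On the Navier–Stokes initial value problem I*, Arch. Rational Mech. Anal. 16 (1964).
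11. D. Henry, *Geometric Theory of Semilinear Parabolic Equations*, Lecture Notes in Math. 840, Springer, 1981.
12. H. Ji, J. Goodman, *Taylor–Couette flow for astrophysical purposes*, arXiv:2212.08741.
13. T. Li, P. Zhang, Y. Zhang, *Nonlinear asymptotic stability of 2D Taylor–Couette flow in the exterior disk*, arXiv:2503.20253.
14. S. Maretzke, B. Hof, M. Avila, *Transient growth in linearly stable Taylor–Couette flows*, J. Fluid Mech. 742 (2014), 254–290.
15. V. I. Yudovich, *The Linearization Method in Hydrodynamical Stability Theory*, Amer. Math. Soc., 1989.
16. J. L. Synge, *On the stability of a viscous liquid between rotating coaxial cylinders*, Proc. Roy. Soc. London A 167 (1938).
17. D. Wan, R. Bose, M. Zhang, X. Zhu, *Linear instability in thermally-stratified quasi-Keplerian flows*, arXiv:2410.04913.
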